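\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ft}{\widetilde F}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}

\title{Optimal Deterministic Algorithms for Non-monotone Submodular Maximization under Matroid and Cardinality Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether randomization helps in maximizing a non-negative, non-monotone submodular function subject to a matroid constraint. Our main result is that it does not improve the approximation ratio. If a randomized algorithm achieves ratio $\rho$ with subexponentially many value queries, then for every fixed $\eps>0$ our deterministic polynomial-time algorithm achieves $\rho-\eps$. We prove the same statement for the special case of a cardinality constraint. In particular, we improve the best deterministic ratio for both problems from $0.401$ \citep{chen26b} to $2\sqrt3-3-\eps\approx0.464$.

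The analysis reduces the approximation guarantee to a zero-sum game against an adversary who picks the coordinates of the optimum. The algorithm plays so that its forecast of these coordinates passes a finite list of tests built from marginal values. We show that if the tests are passed and the output is poor, then the play can be converted into an instance that is equally hard for every randomized algorithm.
\end{abstract}

\section{Introduction}

A function $f:2^N\to\mathbb{R}_{\ge0}$ on a ground set of $n$ elements is \emph{submodular} if
\[
f(S\cup T)+f(S\cap T)\le f(S)+f(T)\qquad\text{for all }S,T\subseteq N.
\]
This paper is about maximizing such a function over the independent sets of a matroid. The function need not be monotone. It is given by a value oracle, and the matroid by an independence oracle. Two standard examples follow.

\smallskip\noindent
\textbf{Cuts with quotas.} The goal is a maximum directed cut whose source side contains at most a prescribed number of vertices from each group.

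\noindent
\textbf{Diverse summaries.} The goal is to select a bounded number of items so as to maximize relevance minus redundancy.

\smallskip
The best known algorithms optimize the multilinear extension of $f$, which they evaluate by sampling. Whether randomization is necessary is a basic question in the area \citep{bf18,bf25}. It is not necessary without constraints \citep{bf18}, or for monotone functions over a matroid \citep{bf24b}. For non-monotone functions over a matroid the question has remained open. The best randomized ratio is $2\sqrt3-3-\eps$ \citep{ad26}, the best deterministic ratio is $0.401$ \citep{chen26b}, and no subexponential algorithm beats $8/17\approx0.471$ \citep{fk26}.

\paragraph{Our results.}
Earlier work derandomized one algorithm at a time. This cannot settle the question unless the algorithm is known to be optimal. We compete with all randomized algorithms at once.
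\begin{quote}
\emph{For non-negative submodular maximization under a matroid constraint, and also under a cardinality constraint, every ratio achievable by a randomized algorithm with $2^{o(n)}$ value queries is achievable, up to any fixed $\eps>0$, in deterministic polynomial time.}
\end{quote}
Our proof does not identify the numerical value of the optimal ratio. The running time is $n^{C(\eps)}$ for a very large $C(\eps)$, so the algorithms are not practical.

Our analysis resembles one that \citet{nrw18} used to extend the bi-greedy algorithm of \citet{bfns15} to continuous submodular functions. They reduce the approximation guarantee to zero-sum games in which an adversary chooses a coordinate of the optimum. The payoffs are marginal values along chains that the algorithm can evaluate, and the reduction needs no coordinate-wise concavity. Similarly, the deterministic substitute that we use for the multilinear extension is submodular on the hypercube, but it is not coordinate-wise concave.

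Two things differ in our setting. The matroid couples the coordinates, so we play one game over all coordinates, by online learning. Also, we do not know the target ratio, so we cannot design one payoff that certifies it. We use many payoffs, which together say that the optimum looks like a random set drawn according to the algorithm's forecast. This property lets us hide the optimum from a randomized algorithm.

\paragraph{Further related work.}
Deterministic ratios for matroids include $1/4-\eps$ \citep{lmns10}, $1/e-\eps$ \citep{bf25} and $0.385-\eps$ \citep{chen26a}. The $0.401$ algorithm derandomizes that of \citet{bf24a}. The recent randomized algorithms of \citet{al26} and \citet{ad26} run an online linear optimizer over the feasible polytope, as ours does.

We use two derandomization tools due to others. One is the rounding theorem of \citet{bf25}. The other is the Gaussian construction of \citet{auv26}, who approximate the mean of a submodular function under the uniform distribution. Lemma~\ref{lem:prg} adapts their argument to other marginals. It does not cover very small marginals, which cannot be avoided under a matroid constraint and which we handle by local search.

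Our tests are a form of calibration \citep{fv98}. Our hard instances build on \citet{fmv11} and \citet{ogv11}, and they use the cutoff-and-regularize technique of \citet{v13}. Proving optimality without knowing the ratio is in the spirit of \citet{r08}.

\paragraph{Extensions and greedy vectors.}
Let $P$ be the matroid polytope, $O$ an optimal set, and $\OPT=f(O)$. Arithmetic on oracle answers has unit cost. We delete loops and scale $f$, unless it is identically zero, so that its maximum over sets of size at most one is $1$. Then $f\le n$ and $\OPT\ge1$. We write $h(e\mid S)=h(S+e)-h(S)$ and $g(S)=\sum_{e\in S}g_e$.

The multilinear extension $F(x)$ is the expectation of $f$ when each element $e$ is included independently with probability $x_e$. A function on a box is \emph{DR-submodular} if its increments along each coordinate are non-increasing in all coordinates. For a smooth function, this means that all Hessian entries are non-positive. We use the following standard facts \citep{ccpv11,s03}.
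\begin{itemize}
\item[(F1)] $F$ is DR-submodular, and so it is concave along non-negative directions. In particular $F(\lambda x)\ge\lambda F(x)$ for $\lambda\in[0,1]$. Also $F\le\OPT$ on $P$. Hence $F(x)\le c\,\OPT$ if $c\ge1$ and $x\in cP\cap[0,1]^N$.
\item[(F2)] Let $h$ be submodular. The \emph{greedy vector} $g$ of an ordering lists the marginal value of each element given its predecessors. It satisfies $g(W)\le h(W)-h(\emptyset)$, with equality when $W$ is the whole ground set. If $0\le h\le B$, then $\|g\|_1\le2B$. The Lov\'asz extension $\hat h(x)=\int_0^1h(\{e:x_e>s\})\,ds$ equals $h(\emptyset)+\max_g\langle g,x\rangle$, and ordering by decreasing $x_e$ attains the maximum. Thus $\hat h$ is $2B$-Lipschitz in $\|\cdot\|_\infty$, and $\E[h(S)]\ge\hat h(x)$ for every random set $S$ with marginals $x$.
\item[(F3)] If a random set $S$ differs from a fixed set $A$ in each element with probability at most $\gamma$, then $\E[f(S)]\ge(1-2\gamma)f(A)$, by (F2). By coupling, $|F(x)-F(x')|\le2B\|x-x'\|_\infty/\gamma$ whenever $f\le B$ and $x,x'\in[\gamma,1-\gamma]^N$.
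\end{itemize}

\section{Matroid Constraints: Forecast and Round}

We first state the two tools. Their proofs are in the supplement.

\begin{lemma}[after \citealp{auv26}]\label{lem:prg}
Fix $\gamma,\zeta>0$. In polynomial time one can list a distribution over vectors $\theta\in(0,1]^N$ such that, for every non-negative submodular $f$, the function $\Ft(x)=\E[f(\{e:\theta_e\le x_e\})]$ satisfies
\[
|\Ft(x)-F(x)|\le\zeta\max_{S\subseteq\operatorname{supp}x}f(S)
\]
whenever all coordinates of $x$ lie in $\{0,1\}\cup[\gamma,1-\gamma]$.
\end{lemma}

The function $\Ft$ can be evaluated exactly, and it is submodular on the hypercube. In particular, for $x\le x'$, its value at the point that equals $x'$ on $W$ and $x$ elsewhere is a submodular function of $W$.

\begin{lemma}[after \citealp{bf25}]\label{lem:round}
Fix $K,\gamma,\eps$. Suppose $x\in P$ has at most $K+1$ distinct nonzero coordinate values, all in $[\gamma,1-\gamma]$. Then an independent set of value at least $F(x)-\eps\,\OPT$ can be found in deterministic polynomial time.
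\end{lemma}

\paragraph{Scales.}
Let $1/\eps\ge10$ be an integer. We define $1/\eps$ \emph{scales}, starting from $\delta_0=1$. Scale $j$ has the following parameters, whose index $j$ we suppress:
\[
K+1=\frac1{\eps\delta_{j-1}},\qquad p_k=\frac{k}{K+1},\qquad \eta=\frac{\eps}{4(K+1)}.
\]
Let $L$ and $\xi$ be the constants that Proposition~\ref{prop:hard} below provides for $(\eps,K)$. Let $\ell$ be a perfect square, divisible by $1/\eta$ and sufficiently large in terms of $\eps,K,L,\xi$. Put
\[
\kappa=\ell^{-1/2},\qquad \delta_j=\ell^{-2},\qquad Q=[\eta,1-\eta]^K\times[\eta,L].
\]
A \emph{grid point} is a point of $Q$ whose coordinates are multiples of $1/\ell$. At this scale, $\Ft$ is the function of Lemma~\ref{lem:prg} with $\gamma=\eta/\ell$ and $\zeta=\ell^{-4}$. Finally, let $\tau=\delta_{1/\eps}$. All these numbers depend only on $\eps$.

\paragraph{States.}
A \emph{forecast} is a point $x\in P$. At scale $j$ it determines the \emph{heavy types} $T_1,\dots,T_K$ and the \emph{light set} $Z$:
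\[
T_k=\{e:x_e\ge\delta_{j-1},\ p_k<x_e\le p_{k+1}\},\qquad Z=\{e:x_e<\delta_j\}.
\]
The other elements, those with $\delta_j\le x_e<\delta_{j-1}$, are \emph{ignored} at this scale. The numbers $\ell p_k$ are integers. Therefore
\[
\Big\{w\in[0,1]^Z:\ \sum_kp_k\one_{T_k}+w/\ell\in P\Big\}
\]
is an integral polymatroid inside the unit cube, and so it is the polytope of a matroid $\mathcal M_j(x)$ on $Z$. This polytope contains $\ell x|_Z$.

A \emph{state} consists of a forecast $x$ and, at each scale, an independent set $D$ of $\mathcal M_j(x)$. The set $D$ stands in for the light part of the forecast. We write
\[
X(y,t)=\sum_ky_k\one_{T_k}+\frac t\ell\,\one_D .
\]
Thus $X(p,1)\in P$, where $p=(p_1,\dots,p_K)$.

\paragraph{Tests.}
A test assigns to every state a vector $g\in\mathbb{R}^N$ and a number $r$. Both are zero where we do not specify them. Greedy vectors use a fixed ordering unless stated otherwise. Each scale has the following tests.
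\begin{itemize}
\item \emph{Balance tests}, two for each $k$ and each grid point $(y,t)$. Let $g^\circ$ be the greedy vector of $h(W)=\Ft(X(y,t)+\kappa\one_W)$ on $T_k$. The two tests have $g_e=\pm g^\circ_e\,p_k/x_e$ for $e\in T_k$.
\item \emph{Slope tests}, one for each grid point $(y,t)$. Put $q=t/\ell$ and $h(W)=\Ft(X(y,0)+q\one_W)/q$ for $W\subseteq Z$. On $Z\setminus D$, let $g_e=h(e\mid D)$. On $D$, let $g$ be $1-q$ times the greedy vector of the restriction of $h$ to $D$. Let
\[
r=\sum_{e\in Z\setminus D}x_e\,h(e\mid D)-\frac1\ell\sum_{e\in D}h(e\mid D-e).
\]
\item One \emph{monotonicity test}. Let $g^\circ$ be the greedy vector of $h(W)=\Ft(X(\one,L)\vee\one_W)$ on $Z$, in order of decreasing $x_e$. The test has $g=-g^\circ$.
\end{itemize}
The number of tests depends only on $\eps$. We index the tests of all scales by $i$, and write $g^i,r_i,h_i$ for their data. Algorithm~\ref{alg:main} uses a net, a number of rounds and a step size, which are fixed in Section~\ref{sec:game}.

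\begin{algorithm}[ht]
\small
\caption{Forecast and Round}\label{alg:main}
\textbf{input}: a function $f$, a matroid, an accuracy $\eps$\;
\For{each $\lambda$ in a net of the probability distributions over tests}{
 $x\leftarrow0$\;
 \For{each round}{
  \For{each scale $j$}{
   Let $\Psi=\sum_i\lambda_ih_i$, summed over the slope tests of scale $j$\;
   $D\leftarrow\emptyset$\;
   While adding, dropping or swapping one element keeps $D$ independent in $\mathcal M_j(x)$ and raises $\Psi(D)$ by more than $\eps\tau/n$, make this change\;
   For each grid point with $(1-3\eps)X(y,t)\in P$, round this vector by Lemma~\ref{lem:round}\;
  }
  Take a projected gradient step from $x$, within $P$, in the direction $\sum_i\lambda_ig^i$\;
 }
}
\Return{the best set $\widehat S$ obtained by rounding}
\end{algorithm}

\begin{theorem}\label{thm:matroid}
Suppose that some randomized algorithm with $2^{o(n)}$ value queries has expected approximation ratio $\rho$ for non-negative submodular maximization over partition matroids. Then, for every matroid and every non-negative submodular $f$, Algorithm~\ref{alg:main} returns an independent set with
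\[
f(\widehat S)\ge(\rho-16\eps)\,\OPT .
\]
The algorithm is deterministic and runs in polynomial time for fixed $\eps$.
\end{theorem}

\citet{ad26} give a randomized polynomial-time $(2\sqrt3-3-\eps)$-approximation for non-negative submodular maximization over a matroid. Rescaling $\eps$ gives the following.

\begin{corollary}
For every fixed $\eps>0$, non-negative submodular maximization over a matroid has a deterministic polynomial-time $(2\sqrt3-3-\eps)$-approximation.
\end{corollary}

\subsection{Analysis of Forecast and Round (proof of Theorem~\ref{thm:matroid})}

\subsubsection{Reduction to a zero-sum game.}

The algorithm player chooses a state. The adversary holds the optimum $O$ and chooses a test $i$. The adversary's payoff is
\[
\pi_i=r_i+\sum_{e\in N}g^i_e\,\big(\one[e\in O]-x_e\big).
\]

\begin{lemma}\label{lem:reduction}
Suppose there is a distribution $\mu$ over the states visited by Algorithm~\ref{alg:main} such that $\E_\mu[\pi_i]\le3\tau$ for every test $i$. Then $f(\widehat S)\ge(\rho-16\eps)\OPT$.
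\end{lemma}

To prove this, we summarize the play by two functions of variables $(u,v,t)$. Here $u_k$ is the density of the optimal elements of type $k$, $v_k$ is the density of the other elements of that type, and $t/\ell$ is the density of $D$. The function $H_1$ also includes all light optimal elements, whereas $H_0$ does not add them. The next definition records what the tests enforce.

\begin{definition}\label{def:pair}
Let $H_0,H_1$ be polynomials that are non-negative and DR-submodular on $[0,1]^K\times[0,1]^K\times[0,L]$. Put
\[
d=H_1-H_0,\qquad G(y,t)=H_0(y,y,t),\qquad a_k(y,t)=\partial_{u_k}H_0(y,y,t)-p_k\,\partial_{y_k}G(y,t).
\]
The pair is \emph{$\xi$-calibrated} if the following hold.
\begin{itemize}
\item[(C1)] On the whole domain, $-\xi\le d\le1$, $\partial_td\le\xi$, $\partial_tH_0\ge-\xi$, and $d$ is non-increasing in $(u,v)$.
\item[(C2)] $\int_Q|a_k|\le\xi$ for every $k$, and $\int_Q\big(d(y,y,t)-\partial_tG(y,t)\big)^+\le\xi$.
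\end{itemize}
\end{definition}

A \emph{budget region} is a set $\Y\subseteq[0,1]^K\times[0,\infty)$ of one of two kinds. The first is the box $\{y\le p,\ t\le1\}$. The second is a halfspace region
\[
\Y_c=\Big\{(y,t):\ \sum_kc_ky_k+c_0t\le\sum_kc_kp_k+c_0\Big\},
\]
where $c_0,\dots,c_K$ are positive rationals such that $t\le2/\eps$ throughout $\Y_c$. Let $\Y^+$ be the set of $(y',t')\in Q$ such that $y'\le y+2\eta\one$ and $t'\le(1+\eta)(t+\eta)$ for some $(y,t)\in\Y$. Define
\[
U=\min\{H_1(u,v,t):u\ge(1-2\eta)\one,\ v\le2\eta\one,\ t\le3\eta\},\qquad V=\max_{\Y^+}G .
\]

\begin{proposition}\label{prop:hard}
There are an integer $L\ge K+1$ and a number $\xi>0$, depending only on $\eps$ and $K$, with the following property. For every $\xi$-calibrated pair and every budget region $\Y$,
\[
\rho\,(1-\eps)\,U\le V+4\eps .
\]
Here $\rho$ is any ratio achieved by a randomized algorithm with $2^{o(n)}$ value queries, for partition matroids if $\Y$ is the box, and for cardinality constraints if $\Y=\Y_c$.
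\end{proposition}

We prove the proposition in Section~\ref{sec:hard}.

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:reduction}}]
Draw a state from $\mu$. At scale $j$, form $O'\subseteq O$ as follows. Keep all light elements, discard all ignored elements, and keep each $e\in O\cap T_k$ independently with probability $p_k/x_e\ge1-\eps$. In a given state, an element is ignored at no more than one scale. So for a uniformly random scale, each element of $O$ is discarded with probability at most $2\eps$. By (F3), we can fix a scale at which
\begin{equation}\label{eq:goodscale}
\E[f(O')]\ge(1-4\eps)\OPT .
\end{equation}

Let $X(u,v,t)$ equal $u_k$ on $T_k\cap O'$, $v_k$ on $T_k\setminus O'$, $t/\ell$ on $D$, and $0$ elsewhere. Define
\[
H_0=\frac{\E\big[F(X(u,v,t))\big]}{\OPT},\qquad H_1=\frac{\E\big[F(X(u,v,t)\vee\one_{O\cap Z})\big]}{\OPT}.
\]
These are non-negative DR-submodular polynomials. We show that they are $\xi$-calibrated when $\ell$ is large.

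In the rest of this proof, all values are measured in units of $\OPT$, and $O(\cdot)$ hides constants that depend only on $\eps,K,L$. Since $\OPT\ge1$, all expected payoffs are still at most $3\ell^{-2}$. We have $X(u,v,t)\le\max\{L,t\}\cdot X(p,1)$, so (F1) gives $F(X(u,v,t))\le\max\{L,t\}$. The indicator vector of $O\cup D\cup\bigcup_kT_k$ lies in $(\ell+1)P$. Hence Lemma~\ref{lem:prg} gives
\begin{equation}\label{eq:close}
|\Ft-F|\le2\ell^{-3}
\end{equation}
at all points where we compare these functions below.

\paragraph{$\square$ Condition (C1).}
Submodularity shows that $d$ is non-increasing in $(u,v)$. It also gives $d\le1$, since $f(S\cup A)-f(S)\le f(A\setminus S)\le1$ for $A\subseteq O$.

Let $X=X(u,v,t)$ with $t\le L\le\ell/2$, and let $W\subseteq D$. Concavity gives
\[
0\le F(X\vee\one_W)\le F(X)+(1-t/\ell)\sum_{e\in W}\partial_eF(X),
\]
so $\sum_{e\in W}\partial_eF(X)\ge-2L$. Taking $W=D$ gives $\partial_tH_0\ge-2L/\ell$. Taking $W=D\cap O$ gives
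\[
\partial_td=\frac1\ell\,\E\Big[\sum_{e\in D\setminus O}\big(\partial_eF(X\vee\one_{O\cap Z})-\partial_eF(X)\big)-\sum_{e\in D\cap O}\partial_eF(X)\Big]\le\frac{2L}\ell .
\]
It follows that $d\ge d(\one,\one,L)-2L^2/\ell$ everywhere.

Now consider the monotonicity test. Since $x_e<\ell^{-2}$ on $Z$ and $h\ge0$, we have $\langle g^\circ,x\rangle=\hat h(x|_Z)-h(\emptyset)\ge-\ell^{-2}h(\emptyset)$. By (F2) and the payoff bound,
\[
\E[h(O\cap Z)-h(\emptyset)]\ge\E[g^\circ(O\cap Z)]\ge\E\langle g^\circ,x\rangle-3\ell^{-2}\ge-O(\ell^{-2}).
\]
By \eqref{eq:close}, the left side is $d(\one,\one,L)\pm O(\ell^{-3})$. Thus (C1) holds for large $\ell$.

\paragraph{$\square$ Condition (C2), heavy types.}
Fix $k$ and a grid point $(y,t)$. The two balance tests say that
\[
\E[g^\circ(O'\cap T_k)]=p_k\,\E[g^\circ(T_k)]\pm3\ell^{-2}.
\]
Apply (F2) to $T_k\cap O'$, to $T_k\setminus O'$ and to $T_k$, and then use \eqref{eq:close}. Writing $y^+=y+\kappa\mathbf e_k$, we get
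\begin{equation}\label{eq:balance}
\begin{aligned}
H_0(y^+,y,t)-G(y,t)&\ge p_k\big(G(y^+,t)-G(y,t)\big)-O(1/\ell),\\
H_0(y,y^+,t)-G(y,t)&\ge(1-p_k)\big(G(y^+,t)-G(y,t)\big)-O(1/\ell).
\end{aligned}
\end{equation}
For $t\le2L$, the functions $H_0,H_1$ are coordinate-wise concave and take values in $[0,2L+1]$. So they are $O(1)$-Lipschitz on $[\eta/2,1-\eta/2]^{2K}\times[\eta/2,L]$, and \eqref{eq:balance} extends from the grid to all of $Q$.

Divide \eqref{eq:balance} by $\kappa$ and use concavity on both sides. This gives
\begin{align*}
\partial_{u_k}H_0(y,y,t)&\ge p_k\,\partial_{y_k}G(y^+,t)-O(\kappa),\\
\partial_{v_k}H_0(y,y,t)&\ge(1-p_k)\,\partial_{y_k}G(y^+,t)-O(\kappa).
\end{align*}
The left sides sum to $\partial_{y_k}G(y,t)$. Therefore
\[
|a_k(y,t)|\le\partial_{y_k}G(y,t)-\partial_{y_k}G(y^+,t)+O(\kappa).
\]
Integrating in $y_k$ first and using the Lipschitz bound gives $\int_Q|a_k|=O(\kappa)$.

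\paragraph{$\square$ Condition (C2), light elements.}
Fix a grid point and its slope test. Put $X=X(y,t)$ and $A=(O\cap Z)\setminus D$. We use, in turn, submodularity, concavity, \eqref{eq:close}, and the definition of $g$ with (F2):
\begin{align*}
F(X\vee\one_{O\cap Z})-F(X)
&\le\big[F(X+\one_A)-F(X)\big]+\big[F(X+(1-q)\one_{O\cap D})-F(X)\big]\\
&\le\tfrac1q\big[F(X+q\one_A)-F(X)\big]+\tfrac{1-q}q\big[F(X)-F(X-q\one_{O\cap D})\big]\\
&\le h(D\cup A)-h(D)+(1-q)\big[h(D)-h(D\setminus O)\big]+O(\ell^{-2})\\
&\le g(O)+O(\ell^{-2}).
\end{align*}
If $\pi$ is the payoff of this test, then
\[
g(O)=\pi+\sum_{e\in D}x_eg_e+\frac1\ell\sum_{e\in D}h(e\mid D-e).
\]
On subsets of $D$ we have $h=O(\ell)$. By (F2) and $x_e<\ell^{-2}$, the middle term is $O(1/\ell)$.

For the last term, obtain $D'$ from $D$ by deleting each element independently with probability $\kappa/t$. Submodularity gives $h(D)-\E[h(D')]\ge\frac\kappa t\sum_{e\in D}h(e\mid D-e)$. By \eqref{eq:close} and the multilinearity of $F$,
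\[
\frac1\ell\sum_{e\in D}h(e\mid D-e)\le\frac{F(X(y,t))-F(X(y,t-\kappa))}{\kappa}+O(1/\ell).
\]
Take expectations, and extend from the grid by the Lipschitz bound. On all of $Q$ we obtain
\[
d(y,y,t)\le\frac{G(y,t)-G(y,t-\kappa)}\kappa+O(\kappa)\le\partial_tG(y,t-\kappa)+O(\kappa).
\]
Hence $(d-\partial_tG)^+\le\partial_tG(y,t-\kappa)-\partial_tG(y,t)+O(\kappa)$, and the integral of the right side is $O(\kappa)$. Thus (C2) holds for large $\ell$.

\paragraph{$\square$ The approximation ratio.}
Let $\Y$ be the box. In the definition of $U$, the argument of $F$ is within $2\eta$ of $\one_{O'}$ in every coordinate. So (F3) and \eqref{eq:goodscale} give $U\ge(1-4\eta)(1-4\eps)\ge1-5\eps$.

By the choice of $\eta$, every state satisfies
\begin{equation}\label{eq:feasible}
X(y,t)\in(1+3\eps)P\qquad\text{for all }(y,t)\in\Y^+ .
\end{equation}
Round such a point $(y,t)$ down to the grid. This changes $G$ by $O(1/\ell)\le\eps$. For the resulting vector $X$, the algorithm rounds $(1-3\eps)X$, so $f(\widehat S)\ge(1-3\eps)F(X)-\eps$. Since $F(X)\le1+3\eps$, this gives $F(X)\le f(\widehat S)+5\eps$. Hence $V\le f(\widehat S)+6\eps$, and Proposition~\ref{prop:hard} yields $f(\widehat S)\ge\rho-16\eps$.
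\end{proof}

\subsubsection{Analyzing the zero-sum game.}\label{sec:game}

Since $f\le n$, all entries of the vectors $g^i$ are $O_\eps(n)$, and all payoffs are $O_\eps(n^2)$ in absolute value. Choose the net so that replacing any $\lambda$ by the nearest net point changes $\sum_i\lambda_i\pi_i$ by at most $\tau$.

Online gradient ascent with the standard step size has average regret at most the diameter of $P$, times the largest gradient norm, divided by the square root of the number of rounds \citep{z03}. This holds for every sequence of gradients. Choose $O_\eps(n^4)$ rounds so that the average regret is at most $\tau$.

\begin{proposition}\label{prop:game}
There is a distribution $\mu$ over the visited states such that $\E_\mu[\pi_i]\le3\tau$ for every test $i$.
\end{proposition}

\begin{proof}
Fix $\lambda$ in the net, a round and a scale. Let $J\subseteq Z\setminus D$ be independent in $\mathcal M_j(x)$. By the bijective exchange property of matroid bases \citep[Corollary~39.12a]{s03}, each $e\in J$ can either be added to $D$ or be swapped for some $e'\in D$, and the elements $e'$ can be chosen distinct.

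Local optimality gives three bounds. An element that can be added has $\Psi(e\mid D)\le\eps\tau/n$. A swapped pair has
\[
\Psi(e\mid D)\le\Psi(e\mid D-e')\le\Psi(e'\mid D-e')+\eps\tau/n .
\]
Every $e'\in D$ has $\Psi(e'\mid D-e')\ge-\eps\tau/n$. Summing, we get
\[
\sum_{e\in J}\Psi(e\mid D)\le\sum_{e\in D}\Psi(e\mid D-e)+\eps\tau .
\]
The vector $\ell x|_{Z\setminus D}$ is a convex combination of indicators of such sets $J$. Average over them, divide by $\ell$, and sum over the scales. This gives $\sum_i\lambda_ir_i\le\tau$ in every round.

By the regret bound, some round has $\langle\sum_i\lambda_ig^i,\one_O-x\rangle\le\tau$. Its state has $\sum_i\lambda_i\pi_i\le2\tau$. So for every distribution $\lambda$, in the net or not, some visited state has $\sum_i\lambda_i\pi_i\le3\tau$. The minimax theorem, applied to the finite game of visited states against tests, gives $\mu$.
\end{proof}

Lemma~\ref{lem:reduction} and Proposition~\ref{prop:game} give the approximation guarantee of Theorem~\ref{thm:matroid}. The distribution $\mu$ depends on $O$, and the algorithm never computes it.

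\subsection{From Calibrated Pairs to Hard Instances (proof of Proposition~\ref{prop:hard})}\label{sec:hard}

The plan is to modify the pair so that a typical query reveals only how many elements it takes from each part of the ground set. The heavy optimal elements are hidden by a cutoff near the diagonal $u=v$. The light optimal elements are hidden in a very large pool. An algorithm may query much of this pool, where we have no calibration, so we also fade out their special effect as $t$ grows.

Write $z=(u,v)$, $\Delta=u-v$ and $\bar y_k=p_ku_k+(1-p_k)v_k$. Inequalities between vectors or matrices are entrywise, and Hessians are taken in the variables $u,v,t$ (and later $w$). The order in which we choose constants matters:
\begin{itemize}
\item $C\ge1$ is a sufficiently large constant depending only on $\eps$ and $K$.
\item $C_1=4\exp(4)(K+1)C^2$, $\Lambda=\lceil2C_1(K+1)/\eps^2\rceil$, and $L=5\Lambda$.
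\item $\xi\le1$ is sufficiently small in terms of $\eps,K,\Lambda$. The notation $O(\xi)$ hides constants depending only on these three numbers.
\item The parameters $s$, $r_0$ and $\beta$ come last, and may depend on the pair $(H_0,H_1)$.
\end{itemize}

\paragraph{Step 1: smoothing.}
Let $\omega\in[\eta,2\eta]^K$ and $\nu\in[1,1+\eta]$ be independent, with fixed smooth densities supported in these sets. For $z\in[0,1]^{2K}$ and $t\in[0,4\Lambda]$, define
\[
A_i(z,t)=\E\big[H_i\big((1-3\eta)u+\omega,\ (1-3\eta)v+\omega,\ \nu(t+\eta)\big)\big],\qquad i=0,1 .
\]
Put $\bar d=A_1-A_0$ and $\Gamma(y,t)=A_0(y,y,t)$. The functions $A_i$ are non-negative and DR-submodular, and they satisfy (C1) with $2\xi$ in place of $\xi$. Moreover,
\begin{equation}\label{eq:dbounds}
\|\nabla_z\bar d\|_\infty\le C,\qquad|\partial_t\bar d|\le C/(t+\eta).
\end{equation}
For the first bound, $\partial_{u_k}\bar d$ and $\partial_{v_k}\bar d$ are both non-positive. Their sum is bounded by integrating by parts in $\omega_k$ and using $|d|\le1$. The second bound follows by integrating by parts in $\nu$. Neither bound depends on $\Lambda$.

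Let $\bar a_k(y,t)=\partial_{u_k}A_0(y,y,t)-p_k\partial_{y_k}\Gamma(y,t)$. This is the integral of $a_k$ over $Q$ against a fixed smooth kernel. By (C2), $\bar a_k$ and its derivatives of order at most two are $O(\xi)$. Similarly, (C2) and $(\nu-1)\partial_tG\ge-\xi$ give
\begin{equation}\label{eq:diag}
\bar d\le\partial_tA_0+O(\xi)\qquad\text{when }\Delta=0 .
\end{equation}

\paragraph{Step 2: hiding the heavy elements.}
At fixed $\bar y$, the derivative of $A_0$ in $\Delta_k$ at $\Delta=0$ is $\bar a_k$. Hence
\[
A_0=\Gamma(\bar y,t)+\langle\bar a(\bar y,t),\Delta\rangle+E,\qquad |E|\le M\|\Delta\|^2,\quad\|\nabla E\|\le M\|\Delta\|,
\]
where $M$ depends on the pair and the norm is Euclidean.

Fix a smooth $\psi_0:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. Let $\psi=\psi_0(s^{-1}\log\|\Delta\|)$, with $\psi=0$ at $\Delta=0$. Put
\[
B=\Gamma(\bar y,t)+\psi E .
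\]
The first and second derivatives of $\psi$ are $O(1/(s\|\Delta\|))$ and $O(1/(s\|\Delta\|^2))$. Therefore
\[
\nabla^2B=(1-\psi)\nabla^2\big[\Gamma(\bar y,t)\big]+\psi\nabla^2A_0-\psi\nabla^2\langle\bar a,\Delta\rangle\pm O(M/s).
\]
Also $B-A_0=-\langle\bar a,\Delta\rangle-(1-\psi)E$, and $1-\psi$ vanishes when $\|\Delta\|\ge\exp(-s)$. Choose $s$ large. Then $\nabla^2B\le O(\xi)$, and both $B-A_0$ and its gradient are $O(\xi)$. Finally, $B=\Gamma(\bar y,t)$ when $\|\Delta\|\le\exp(-2s)$.

\paragraph{Step 3: fading out.}
Let $\chi(t)$ be smooth and non-increasing, equal to $1$ for $t\le\Lambda$ and to $0$ for $t\ge2\Lambda$, with $|\chi'|\le C/\Lambda$ and $|\chi''|\le C/\Lambda^2$. Define
\[
R(y,t)=C_1\Big(K+1-\sum_ky_k\Big)\big(1-\exp(-t/\Lambda)\big)+\eps\Big(2-\exp\Big(-\sum_ky_k\Big)\Big),
\]
\[
W_0=B+R(\bar y,t),\qquad\hat d=\chi\cdot(A_1-B),\qquad W_1=W_0+\hat d .
\]
By the choice of $\Lambda$, we have $R\le3\eps$ for $t\le2/\eps$.

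The Hessian of $B+\hat d$ is $\chi\nabla^2A_1+(1-\chi)\nabla^2B$ plus terms involving $\chi'$ and $\chi''$. Using \eqref{eq:dbounds}, we obtain the following upper bounds on Hessian entries.
\[
\begin{array}{c|ccc}
&(z,z)&(z,t)&(t,t)\\\hline
B\text{ and }B+\hat d&O(\xi)&C^2/\Lambda+O(\xi)&3C^2/\Lambda^2+O(\xi)\\
R(\bar y,t)&-\eps\exp(-K)/(K+1)^2&-4C^2/\Lambda&-4C^2/\Lambda^2
\end{array}
\]
So $W_0$ and $W_1$ are DR-submodular for small $\xi$. They are non-negative because $R\ge\eps$.

Since $\partial_tR\ge4/\Lambda$, condition (C1) gives $\partial_tW_0\ge3/\Lambda$. Together with $\chi'\le0$, condition (C1) also gives $\nabla\hat d\le O(\xi)$. When $\Delta=0$, inequality \eqref{eq:diag} gives
\[
\hat d\le\bar d^{\,+}+O(\xi)\le\partial_tA_0+O(\xi)\le\partial_tW_0-3/\Lambda .
\]
By compactness, there is $r_0\in(0,\exp(-2s)]$ such that
\begin{equation}\label{eq:gap}
\hat d-\partial_tW_0\le-2/\Lambda\qquad\text{if }\|\Delta\|\le r_0\text{ or }t\ge2\Lambda .
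\end{equation}

\paragraph{Step 4: hiding the light elements.}
Let $\varphi$ be the convolution of $a\mapsto(a+1/\Lambda)^+$ with a smooth symmetric density on $[-1/\Lambda,1/\Lambda]$. Then $0\le\varphi'\le1$, $\varphi(a)\ge(a+1/\Lambda)^+$, and $\varphi(a)=0$ for $a\le-2/\Lambda$. Put $b=\varphi(\hat d-\partial_tW_0)$. This function vanishes in both cases of \eqref{eq:gap}.

Extend $b$ and $\hat d$ by zero to $t>4\Lambda$, and extend $W_0$ by $W_0(z,t)=W_0(z,4\Lambda)$. For a small $\beta\in(0,\eta]$ and a new variable $w\in[0,1]$, define
\[
\Omega_0(z,t,w)=
\begin{cases}
W_0(z,t+w)+w\,b(z,t),&w\le\beta,\\
W_0(z,t+\beta)+\beta\,b(z,t)+(w-\beta)\,\hat d(z,t+\beta),&w\ge\beta .
\end{cases}
\]
Let $\Omega=\Omega_0+R'(\bar y,t+w)$, where $R'(y,t)=\eps\big(1-\exp(-t-\sum_ky_k)\big)$. The second branch of $\Omega_0$ is a convex combination of $W_0$ and $W_1$, plus $\beta b$. Hence $\Omega\ge0$.

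We claim that $\Omega$ is DR-submodular. It suffices to check this on the overlapping regions $t>2\Lambda$ and $t<3\Lambda$.

For $t>2\Lambda$, we have $\Omega_0=W_0\big(z,\min\{t+\min\{w,\beta\},4\Lambda\}\big)$. The inner function is monotone and DR-submodular, and $W_0$ is DR-submodular and increasing in its last argument. So $\Omega_0$ is DR-submodular in this region, as is $R'$.

For $t<3\Lambda$, both branches are smooth. Write $o(1)$ for terms that tend to zero uniformly as $\beta\to0$. Let $\partial$ be the derivative in any one of the variables $z,t$.
\begin{itemize}
\item In both branches, the Hessian entries that do not involve $w$ are at most $o(1)$, and $\partial_w^2\Omega_0\le0$.
\item In the first branch, $\partial\partial_w\Omega_0=(1-\varphi')\,\partial\partial_tW_0+\varphi'\,\partial\hat d+o(1)\le O(\xi)+o(1)$.
\item In the second branch, $\partial\partial_w\Omega_0=\partial\hat d\le O(\xi)$.
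\item Across $w=\beta$, the derivative $\partial\Omega_0$ is continuous. The derivative $\partial_w\Omega_0$ drops by $\partial_tW_0+b-\hat d-o(1)\ge1/\Lambda-o(1)>0$.
\end{itemize}
In this region, every Hessian entry of $R'(\bar y,t+w)$ is below a negative constant that depends only on $\eps,K,\Lambda$. This absorbs the errors once $\xi$, and then $\beta$, is small enough. The claim follows.

\paragraph{Step 5: the instance.}
Let $m$ be a large and sufficiently divisible integer. For $k=0,\dots,K$, put $m_k=m$ if $\Y$ is the box, and $m_k=c_km$ if $\Y=\Y_c$. The ground set has the following parts.
\begin{itemize}
\item For $k\ge1$, a part $N_k$ of size $m_k$, with a uniformly random hidden subset $O_k$ of size $p_km_k$.
\item A pool $N_0$ of size $\lceil(8\Lambda+2)/\beta\rceil m_0$, with a uniformly random hidden subset $O_0$ of size $m_0$.
\end{itemize}
A set $S$ has value $f^*(S)=\Omega(u,v,t,w)$, where
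\[
u_k=\frac{|S\cap O_k|}{|O_k|},\qquad v_k=\frac{|S\cap(N_k\setminus O_k)|}{|N_k\setminus O_k|},\qquad t=\frac{|S\cap(N_0\setminus O_0)|}{m_0},\qquad w=\frac{|S\cap O_0|}{m_0}.
\]
This set function is non-negative and submodular. The quantities $\bar y_k=|S\cap N_k|/m_k$ and $\bar t=t+w=|S\cap N_0|/m_0$ do not depend on the hidden sets.

If $\Y$ is the box, the constraint is $|S\cap N_k|\le|O_k|$ for all $k\ge0$. If $\Y=\Y_c$, it is $|S|\le\sum_{k\ge0}|O_k|$. In both cases, feasible sets have $(\bar y,\bar t)\in\Y$. The union of the hidden sets is feasible, and its value is
\[
\Omega(\one,\mathbf 0,0,1)\ge(1-\beta)W_1(\one,\mathbf 0,\beta)\ge(1-\beta)A_1(\one,\mathbf 0,\beta)\ge(1-\eps)U .
\]

Fix any set $S$. By Hoeffding's inequality for sampling without replacement, with probability $1-\exp(-c'm)$ we have $\|\Delta\|\le r_0$ and $w\le\beta\bar t/(8\Lambda+2)+\beta/2$. Here $c'>0$ does not depend on $S$ or $m$. On this event, either $w\le\beta$, or else $\bar t>4\Lambda+1$ and so $t>4\Lambda$. In both cases $f^*(S)$ equals
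\[
f_0(S)=(\Gamma+R)\big(\bar y,\min\{\bar t,4\Lambda\}\big)+R'(\bar y,\bar t\,),
\]
which does not depend on the hidden sets. For feasible $S$ we have $\bar t\le2/\eps$ and $\Gamma(\bar y,\bar t\,)\le V$, so $f_0(S)\le V+4\eps$.

Run the randomized algorithm with oracle $f_0$. The ground set has size $\Theta(m)$, so there are $2^{o(m)}$ queries. With probability tending to one, $f^*$ agrees with $f_0$ on all queries and on the output. The run with oracle $f^*$ is then identical. Since $f^*$ is bounded independently of $m$, the algorithm's expected value is at most $V+4\eps+o(1)$ as $m\to\infty$. It is also at least $\rho(1-\eps)U$. This proves Proposition~\ref{prop:hard}.\qed

\subsection{Polynomial-time Implementation}

The net has constant dimension and inverse-polynomial spacing, so it has polynomial size. Each net point takes polynomially many rounds. Projections to inverse-polynomial accuracy suffice for the regret bound. Frank--Wolfe steps with the matroid greedy algorithm provide them, and keep $x$ a rational point of $P$.

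Membership in $P$, and hence independence in $\mathcal M_j(x)$, can be tested in deterministic polynomial time \citep{c84}. Each local search makes $O_\eps(n^2)$ changes, because $0\le\Psi\le O_\eps(n)$. Each test needs $O(n)$ evaluations of $\Ft$. Finally, every rounded vector has at most $K+1$ distinct nonzero values, all in $[\eta/(2\ell),1-\eta]$, so Lemma~\ref{lem:round} applies. This completes the proof of Theorem~\ref{thm:matroid}.

\section{Cardinality Constraints: Forecast and Round with Profiles}

Now let the constraint be $|S|\le\bar r$ for an integer $\bar r\ge1$. Theorem~\ref{thm:matroid} applies, but a randomized algorithm designed for this case could have a better ratio than any algorithm for partition matroids. To compete with it, we make the tests keep track of the sizes of the types.

At a given scale, let $c_k$ be the smallest multiple of $\eps/K$ that is strictly larger than $|T_k|/\bar r$. We call $(c_1,\dots,c_K)$ the \emph{profile} of the forecast. Since $\sum_k|T_k|\le(K+1)\bar r$, the number of profiles at any scale is at most a constant $\Pi=\Pi(\eps)$.

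We change Algorithm~\ref{alg:main} in two ways. First, each test is replaced by one copy per profile. The data $g,r,h$ of a copy are set to zero when the forecast has a different profile. Second, $\tau$ is replaced by $\eps\tau/\Pi$.

\begin{theorem}\label{thm:card}
Suppose that some randomized algorithm with $2^{o(n)}$ value queries has expected approximation ratio $\rho$ for non-negative submodular maximization under a cardinality constraint. Then the modified algorithm is a deterministic $(\rho-17\eps)$-approximation for this problem, and it runs in polynomial time for fixed $\eps$.
\end{theorem}

\subsection{Analysis of the Modified Algorithm (proof of Theorem~\ref{thm:card})}

The number of tests is still constant. The profile depends on $x$ and not on $D$, so the proof of Proposition~\ref{prop:game} is unchanged. It gives a distribution $\mu$ under which every copy of every test has expected payoff at most $3\eps\tau/\Pi$.

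Fix a scale that satisfies \eqref{eq:goodscale}. Profiles of probability less than $\eps/\Pi$ contribute at most $\eps\,\OPT$ to $\E[f(O')]$. So there is a profile $c$ of probability at least $\eps/\Pi$ with $\E[f(O')\mid c]\ge(1-5\eps)\OPT$. Conditioned on $c$, every original test of this scale has expected payoff at most $3\tau$. The proof of Lemma~\ref{lem:reduction}, applied to the conditional distribution, gives a $\xi$-calibrated pair with $U\ge1-6\eps$.

Put $c_0=1+2\eps-\sum_kc_kp_k$. Consider any state with profile $c$. Since $X(p,1)\in P$, we have $c_0\ge|D|/(\ell\bar r)+\eps$. In particular $t\le2/\eps$ on $\Y_c$, so $\Y_c$ is a budget region. For $(y,t)\in\Y_c$,
\[
\sum_k\frac{|T_k|}{\bar r}\,y_k+\frac{|D|}{\ell\bar r}\,t\le\sum_kc_ky_k+c_0t\le1+2\eps .
\]
Therefore, for $(y',t')\in\Y_c^+$,
\[
\|X(y',t')\|_1/\bar r\le(1+\eta)(1+2\eps)+2\eta(K+1)+2\eta\le1+3\eps .
\]
This is \eqref{eq:feasible}, and as before it implies $V\le f(\widehat S)/\OPT+6\eps$. Proposition~\ref{prop:hard} with the region $\Y_c$ gives $f(\widehat S)\ge(\rho-17\eps)\OPT$.\qed

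\section{Conclusion}

For non-monotone submodular maximization under a matroid or a cardinality constraint, deterministic polynomial-time algorithms and randomized subexponential-query algorithms have the same approximation threshold. For matroids this threshold lies between $2\sqrt3-3$ and $8/17$. Our proof does not determine its value. It would also be interesting to obtain running time $C(\eps)\cdot n^{O(1)}$, and to extend the equivalence to knapsack constraints.

\begin{thebibliography}{99}
\small
\bibitem[Adamczyk et~al.(2026)]{auv26} M.~Adamczyk, R.~Ueltzen, and J.~Vondr\'ak. Optimal universal sets for submodular functions. arXiv:2611.23637, 2026.
\bibitem[Aggarwal and Du(2026)]{ad26} V.~Aggarwal and D.~Du. A $(2\sqrt3-3)$-approximation for online and offline non-monotone DR-submodular maximization. arXiv:2610.21072, 2026.
\bibitem[Aggarwal and Lu(2026)]{al26} V.~Aggarwal and Y.~Lu. Geometry-dependent online and offline approximation for non-monotone DR-submodular maximization. arXiv:2610.00545, 2026.
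\bibitem[Buchbinder and Feldman(2018)]{bf18} N.~Buchbinder and M.~Feldman. Deterministic algorithms for submodular maximization problems. \emph{ACM Transactions on Algorithms}, 14(3), 2018.
\bibitem[Buchbinder and Feldman(2024a)]{bf24a} N.~Buchbinder and M.~Feldman. Constrained submodular maximization via new bounds for DR-submodular functions. In \emph{STOC}, 2024.
\bibitem[Buchbinder and Feldman(2024b)]{bf24b} N.~Buchbinder and M.~Feldman. Deterministic algorithm and faster algorithm for submodular maximization subject to a matroid constraint. In \emph{FOCS}, 2024.
\bibitem[Buchbinder and Feldman(2025)]{bf25} N.~Buchbinder and M.~Feldman. Extending the extension: Deterministic algorithm for non-monotone submodular maximization. In \emph{STOC}, 2025. arXiv:2409.14325.
\bibitem[Buchbinder et~al.(2015)]{bfns15} N.~Buchbinder, M.~Feldman, J.~Naor, and R.~Schwartz. A tight linear time (1/2)-approximation for unconstrained submodular maximization. \emph{SIAM Journal on Computing}, 44(5), 2015.
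\bibitem[Calinescu et~al.(2011)]{ccpv11} G.~Calinescu, C.~Chekuri, M.~P\'al, and J.~Vondr\'ak. Maximizing a monotone submodular function subject to a matroid constraint. \emph{SIAM Journal on Computing}, 40(6), 2011.
\bibitem[Chen et~al.(2026a)]{chen26a} S.~Chen, Y.~Gao, K.~Lin, X.~Sun, and J.~Zhang. Deterministic algorithm for non-monotone submodular maximization under matroid and knapsack constraints. arXiv:2603.11996, 2026.
\bibitem[Chen et~al.(2026b)]{chen26b} S.~Chen, K.~Lin, X.~Sun, and J.~Zhang. A deterministic $0.401$-approximation for non-monotone submodular maximization under matroid constraints. arXiv:2610.16785, 2026.
\bibitem[Cunningham(1984)]{c84} W.~H. Cunningham. Testing membership in matroid polyhedra. \emph{Journal of Combinatorial Theory, Series B}, 36(2), 1984.
\bibitem[Feige et~al.(2011)]{fmv11} U.~Feige, V.~Mirrokni, and J.~Vondr\'ak. Maximizing non-monotone submodular functions. \emph{SIAM Journal on Computing}, 40(4), 2011.
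\bibitem[Feldman and Kuhnle(2026)]{fk26} M.~Feldman and A.~Kuhnle. Stronger hardness for submodular maximization subject to a matroid constraint. arXiv:2610.07387, 2026.
\bibitem[Foster and Vohra(1998)]{fv98} D.~Foster and R.~Vohra. Asymptotic calibration. \emph{Biometrika}, 85(2), 1998.
\bibitem[Lee et~al.(2010)]{lmns10} J.~Lee, V.~Mirrokni, V.~Nagarajan, and M.~Sviridenko. Maximizing nonmonotone submodular functions under matroid or knapsack constraints. \emph{SIAM Journal on Discrete Mathematics}, 23(4), 2010.
\bibitem[M\"uller(2001)]{m01} A.~M\"uller. Stochastic ordering of multivariate normal distributions. \emph{Annals of the Institute of Statistical Mathematics}, 53(3), 2001.
\bibitem[Niazadeh et~al.(2018)]{nrw18} R.~Niazadeh, T.~Roughgarden, and J.~R. Wang. Optimal algorithms for continuous non-monotone submodular and DR-submodular maximization. arXiv:1805.09480, 2018.
\bibitem[Oveis Gharan and Vondr\'ak(2011)]{ogv11} S.~Oveis Gharan and J.~Vondr\'ak. Submodular maximization by simulated annealing. In \emph{SODA}, 2011.
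\bibitem[Raghavendra(2008)]{r08} P.~Raghavendra. Optimal algorithms and inapproximability results for every CSP? In \emph{STOC}, 2008.
\bibitem[Schrijver(2003)]{s03} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem[Vondr\'ak(2013)]{v13} J.~Vondr\'ak. Symmetry and approximability of submodular maximization problems. \emph{SIAM Journal on Computing}, 42(1), 2013.
\bibitem[Zinkevich(2003)]{z03} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.
\end{thebibliography}

\appendix
\section*{Supplementary Materials}

\subsection*{A deterministic substitute for the multilinear extension}

The use of nearly orthogonal Gaussians, a random shift and randomized rounding to a grid is due to \citet{auv26}. We need the following comparison theorem \citep{m01,auv26}. Let $(G_e)$ and $(G^*_e)$ be centered Gaussian vectors with unit variances, and suppose that every covariance of $G$ is at most the corresponding covariance of $G^*$. Then, for every non-negative submodular $f$ and all thresholds $a_e$,
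\[
\E[f(\{e:G_e\le a_e\})]\ge\E[f(\{e:G^*_e\le a_e\})].
\]

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:prg}}]
Let $\alpha>0$ be a small rational constant. Put $q=\lceil6/\alpha\rceil$, and let $k=O(\alpha^{-1}\log n)$ be a perfect square with $2^{\alpha k}>n$. At most a $2^{-\alpha k}$ fraction of the words in $[q]^k$ agree with a given word in $\alpha k$ or more positions. So we can greedily choose words $(w_e)_{e\in N}$, any two of which agree in fewer than $\alpha k$ positions. This takes polynomial time.

Let $Y_{i,a}$, for $i\in[k]$ and $a\in[q]$, be independent standard Gaussians. Round each one, independently and without bias, to an adjacent multiple $Y'_{i,a}$ of $\alpha^2$. Put
\[
G_e=k^{-1/2}\sum_iY_{i,w_e(i)},\qquad G'_e=k^{-1/2}\sum_iY'_{i,w_e(i)} .
\]
The $G_e$ have unit variances and covariances at most $\alpha$. Also $\E[\,|G'_e-G_e|\mid Y]\le\alpha^2$.

Let $\Phi$ be the normal distribution function. Fix a non-decreasing, left-continuous function $\Theta:\mathbb R\to(0,1]$ with finitely many rational steps and $|\Theta-\Phi|\le\alpha$. Let $s$ be uniform on $[0,\alpha]$, and set $\theta_e=\Theta(G'_e+s)$.

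Coordinates of $x$ equal to $0$ or $1$ are reproduced exactly. After fixing them and scaling, we may assume that $x\in[\gamma,1-\gamma]^N$ and $0\le f\le1$. There are thresholds $a_e$ with $|\Phi(a_e)-x_e|\le\alpha$ such that the generated set is $S'=\{e:G'_e+s\le a_e\}$. Below, $o(1)$ refers to $\alpha\to0$ and is uniform in $n$, $f$ and $x$.

\emph{Upper bound.} The indicators $\one[e\in S']$ are non-increasing functions of the independent variables $(Y',s)$. Replace them, one at a time, by independent copies. The marginal value of $e$ given the other elements is non-decreasing in $(Y',s)$. By Harris's inequality, its covariance with $\one[e\in S']$ is non-positive. So no replacement lowers the expectation of $f$. The marginals of $S'$ are $x_e+o(1)$, and (F3) gives $\E[f(S')]\le F(x)+o(1)$.

\emph{Lower bound.} Let $S=\{e:G_e+s\le a_e\}$, and condition on $Y$. The marginals of $S$ and $S'$ differ by at most $\alpha^2/\alpha=\alpha$. As $s$ varies, the sets $S$ form a chain, so $\E[f(S)\mid Y]$ equals the Lov\'asz extension at the marginals of $S$. By (F2), $\E[f(S')]\ge\E[f(S)]-2\alpha$.

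For fixed $s$, compare $G$ with $G^*_e=\sqrt\alpha\,Y_0+\sqrt{1-\alpha}\,Y_e$, where $Y_0$ and the $Y_e$ are new independent standard Gaussians. This gives
\[
\E[f(S)]\ge\E[F(x')],\qquad x'_e=\Phi\Big(\frac{a_e-s-\sqrt\alpha\,Y_0}{\sqrt{1-\alpha}}\Big).
\]
With probability $1-o(1)$ we have $\|x'-x\|_\infty=o(1)$. So (F3) gives $\E[f(S')]\ge F(x)-o(1)$.

\emph{Support size.} By Markov's inequality, $\|Y'\|_1\le qk/\alpha$ with probability $1-O(\alpha)$. We condition on this event. It leaves $2^{O_\alpha(k)}=n^{O_\alpha(1)}$ values of $Y'$. For each of them, $\theta$ takes $O_\alpha(n)$ values as $s$ varies. The probabilities of the values of $Y'$ are products of one-dimensional Gaussian integrals. So rational probabilities within total variation distance $\alpha$ can be computed in polynomial time. These changes affect $\E[f(S')]$ by $O(\alpha)$. Choosing $\alpha$ small in terms of $\gamma$ and $\zeta$ finishes the proof.
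\end{proof}

\subsection*{Deterministic rounding}

We use the following case of \citet[Theorem~1.2]{bf25}. Suppose that a constant number of disjoint sets are selected independently with given probabilities, and that the marginal vector of their union lies in $P$. Then a deterministic pipage procedure finds, in polynomial time, an independent set whose value is at least the expected value of the union.

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:round}}]
Restrict the ground set to the support of $x$. Then $f\le\OPT/\gamma$ by (F1). Color the elements with $m$ colors. A \emph{class} consists of the elements with a given color and a given coordinate value, and it may be empty. Select each class independently, with probability equal to its coordinate value. The \emph{value of the coloring} is the expected value of the union. It can be computed exactly when $m$ is constant. It suffices to find a coloring of value at least $F(x)-\eps\,\OPT$.

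Consider a uniformly random coloring, and condition on which pairs of color and coordinate value are selected. The elements then appear independently. Element $e$ appears with probability equal to the selected fraction of the $m$ classes with coordinate value $x_e$. These fractions, of which there are at most $K+1$, concentrate as $m$ grows. By (F3), the expected value of the coloring is at least $F(x)-\eps\,\OPT/2$ for a large constant $m$.

A uniform coloring can be generated from independent random sets $S_{i,a}$, one for each coordinate value $i$ and each color $a<m$. The set $S_{i,a}$ contains every element independently with probability $1/(m-a+1)$. An element with coordinate value $i$ takes the first color $a$ for which it lies in $S_{i,a}$, or color $m$ if there is none.

Fix the selected pairs and all of these sets except one, $S$. The value of the union then has the form $f(A\cup(S\cap A'))$ or $f(A\setminus(S\cap A'))$ for fixed sets $A,A'$. Both are non-negative submodular functions of $S$, bounded by $\OPT/\gamma$. So we may replace the sets one at a time by independent samples from Lemma~\ref{lem:prg}, with margin $1/m$ and accuracy $\eps\gamma/(2(K+1)m)$. The total loss is at most $\eps\,\OPT/2$. The resulting distribution is supported on polynomially many colorings, and we take the best one.
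\end{proof}

\end{document}
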